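# The Freiman–Pigarev exponent 4/3 is not optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freiman and Pigarev proved in 1973 that $|A+A|^{3/4}\le |A-A|\le |A+A|^{4/3}$ for every finite set of integers. We improve the exponent in both inequalities, in every abelian group. We also lower the constant in the entropic sum–difference inequality from $3$ to $e$. This improves Ruzsa's bound $|A-B|\le|A+B|^{3/2}$ and the upper bound $4/3$ in the Gyarmati–Hennecart–Ruzsa problem. In the other direction, we construct sets of integers with $|A+A|>|A-A|^{1.214}$.

## 1. Introduction

Do, Kulkarni, Miller, Moon, Wellens and Wilcox [1] compare sums and differences of sets of lattice points in a polytope, and observe that a simplex has many more differences than sums. Behind their work, and the study of sum-dominant sets in general, is the question of how far apart $|A+A|$ and $|A-A|$ can be. Define
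$$\alpha_+=\sup_A\frac{\log|A+A|}{\log|A-A|},\qquad \alpha_-=\sup_A\frac{\log|A-A|}{\log|A+A|},\qquad \beta=\sup_{A,B}\frac{\log|A-B|}{\log|A+B|},$$
over finite sets of integers with at least two elements. For fixed $K>1$, let $\theta$ be the supremum of those $t$ for which there are arbitrarily large $A,B\subset\mathbb Z$ with $|A+B|\le K|A|$ and $|A-B|\gg|A+B|^t$.

### Previous results

The Plünnecke–Ruzsa inequality (see [13]) states that $|A+B|\le K|A|$ implies $|iB-jB|\le K^{i+j}|A|$. In particular,
$$|A|\,|A-A|\le|A+A|^2,\qquad |A|\,|A+A|\le|A-A|^2. \tag{1.1}$$
Together with $|A\pm A|\le|A|^2$, this gives the Freiman–Pigarev bounds $\alpha_\pm\le4/3$ [2]. To my knowledge, neither has been improved. Kravitz [8] discusses these constants and their generalizations.

Each ingredient of that proof is sharp. Written as comparisons between $|A+A|/|A|$ and $|A-A|/|A|$, both inequalities in (1.1) have the best possible exponent. For the first, this follows from the simplices of Hennecart, Robert and Yudin [5]. For the second, it is a recent theorem of Lin and Li [9].

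The other best published bounds that I know are the following.

- Penman and Wells [11] proved $\alpha_+>1.0305$.
- The simplices of [5] give $\beta\ge\alpha_-\ge\log(1+\sqrt2)/\log2=1.27155\ldots$
- Ruzsa's inequality $|A||B||A-B|\le|A+B|^3$ (see [13]) gives $\beta\le3/2$. Its entropy analogue, also with constant $3$, is in [14].
- Gyarmati, Hennecart and Ruzsa [4] proved $1.14465\le\theta\le4/3$. After improvements by AlphaEvolve and Gerbicz, Zheng [16] obtained $\theta\ge1.173077$. Further numerical improvements have been announced informally; I know of none reaching $1.2$.

### New results

**Theorem 1.** Every finite nonempty subset $A$ of an abelian group satisfies
$$|A-A|\le|A+A|^{4/3-10^{-4}}\qquad\text{and}\qquad|A+A|\le|A-A|^{4/3-10^{-4}}.$$

**Theorem 2.** Let $X,Y$ be finitely supported, possibly dependent, random variables in an abelian group. Let $X',Y'$ be independent with the same respective laws, and put $\bar H=\frac12(H(X)+H(Y))$. Then
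$$H(X-Y)-\bar H\le e\,\big(H(X'+Y')-\bar H\big).$$
Consequently $|A-B|\le|A+B|^{2e/(e+1)}$ for all finite nonempty subsets $A,B$ of an abelian group.

**Theorem 3.** We have $\alpha_+>1.214$ and $\alpha_->1.2718$. For every $K>1$ we have $\theta=2-1/\beta$.

| Constant | Previously published range | Range proved here |
|---|---|---|
| $\alpha_+$ | $[1.0305,\ 4/3]$ | $[1.214,\ 4/3-10^{-4}]$ |
| $\alpha_-$ | $[1.2715,\ 4/3]$ | $[1.2718,\ 4/3-10^{-4}]$ |
| $\beta$ | $[1.2715,\ 3/2]$ | $[1.2718,\ 1.4622]$ |
| $\theta$ | $[1.1730,\ 4/3]$ | $[1.2137,\ 1.3161]$ |

Theorem 1 is the main result. The saving $10^{-4}$ has not been optimized, and the exact values of all four constants remain open.

We use the entropic sumset calculus of Ruzsa and Tao [12, 14], together with conditionally independent copies. Such copies underlie the non-Shannon inequalities of Zhang–Yeung [15] and Matúš [10], the Katz–Tao projection bounds [7], and the entropic Balog–Szemerédi–Gowers lemma [3, 14].

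## 2. Preliminaries for Theorem 1

All random variables have finite support, and logarithms are natural. We use submodularity in the following form: if $U$ determines $W$ and $V$ determines $W$, then
$$H(U,V)\le H(U)+H(V)-H(W).$$
A *copy of $U$ over $W$* is a new variable $U'$ such that $(U',W)$ has the law of $(U,W)$, and $U'$ is conditionally independent of all earlier variables given $W$.

**Lemma 4.** Suppose $X-Y$ determines $(X,Y)$. Put $s=X+Y$, and let $R$ be any random element of the group.

(a) If $R$ is conditionally independent of $(X,Y)$ given $s$, then
$$H(X+R)\le H(s+R)+I(X;Y)+I(R;s).$$

(b) In all cases,
$$H(X,Y)+H(R)\le2H(s+R)+2I(X;Y)+3I(R;s).$$

*Proof.* For (a), we have
$$H(X+R)=H(X+R\mid Y)+I(X+R;Y)\le H(s+R)+I(X,R;Y),$$
and $I(X,R;Y)\le I(X;Y)+I(R;X,Y)=I(X;Y)+I(R;s)$.

For (b), replace $R$ by a copy over $s$, which changes none of the terms. The pair $(X+R,Y+R)$ determines $X-Y$, hence $(X,Y,R)$. Therefore
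$$H(X,Y)+H(R)-I(R;s)\le H(X+R)+H(Y+R).$$
Apply (a) to both terms on the right. ∎

The next lemma says that if subtracting $X$ barely changes $Z$, then $X$ cannot be recovered from $Z+X$ unless $X$ has small entropy.

**Lemma 5.** If $X+Z$ determines $(X,Z)$, then
$$12\,H(X\mid Z)\le H(Z)+78\,I(X;Z-X)+233\,I(X;Z).$$

*Proof.* Put $\kappa=I(X;Z-X)$ and $\iota=I(X;Z)$. Let $X_1,X_2,\dots$ be successive copies of $X$ over $Z$. Set $\Sigma_j=X_1+\dots+X_j$ and $F(j)=H(Z-\Sigma_j)-H(Z)$. Then $F(1)=\kappa-\iota$, and conditional independence gives $I(\Sigma_j;Z)\le j\iota$.

Let $\Sigma=\Sigma_i$ and $\Sigma'=\Sigma_{i+j}-\Sigma_i$. Each of $(Z-\Sigma,\Sigma')$ and $(Z-\Sigma',\Sigma)$ determines $Z-\Sigma_{i+j}$. Their joint entropy is $H(Z)+H(\Sigma\mid Z)+H(\Sigma'\mid Z)$. Submodularity gives
$$F(i+j)\le F(i)+F(j)+(i+j)\iota.$$
Hence $F(j)+j\iota\le j\kappa+b_j\iota$, where $b_1=0$ and $b_j=b_{\lfloor j/2\rfloor}+b_{\lceil j/2\rceil}+j$. The numbers $b_1,\dots,b_{12}$ are
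$$0,2,5,8,12,16,20,24,29,34,39,44,$$
and their sum is $233$.

The pair $(Z-\Sigma_j,\Sigma_{j+1})$ determines $Z+X_{j+1}$, hence $(Z,X_{j+1},\Sigma_j)$. Comparing entropies gives
$$H(X\mid Z)\le F(j)+j\iota+H(\Sigma_{j+1})-H(\Sigma_j).$$
Sum over $0\le j\le11$ and use
$$H(\Sigma_{12})\le H(\Sigma_{12}\mid Z)+12\iota\le H(Z)+F(12)+12\iota.$$
We obtain $12H(X\mid Z)\le H(Z)+\sum_{j=1}^{12}(j\kappa+b_j\iota)$. ∎

**Normalization.** Let $L$ be whichever of $\log|A-A|$ and $\log|A+A|$ we wish to bound, and let $M$ be the other. Define $\ell,\varepsilon,a$ by
$$L=4\ell,\qquad M=3\ell+\varepsilon,\qquad a=2M-L=2\ell+2\varepsilon.$$
By (1.1), $\log|A|\le a$. Thus every $A$-valued variable has entropy at most $a$. Also $L\le2a$, so $\varepsilon\ge0$. To prove Theorem 1 it suffices to show
$$\ell\le4400\,\varepsilon, \tag{2.1}$$
since then $L\le(\frac43-\frac4{39603})M$.

We always apply Lemma 4 with $H(X,Y)=L$, with $H(X),H(Y)\le a$, and with $H(s+R)\le M$. Then $I(X;Y)\le4\varepsilon$, and its conclusions (a) and (b) give
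$$H(X+R)\le3\ell+5\varepsilon+I(R;s), \tag{2.2}$$
$$H(R)\le2\ell+10\varepsilon+3I(R;s). \tag{2.3}$$
On a first reading of Sections 3 and 4, one may set $\ell=1$ and $\varepsilon=0$ and follow the contradiction.

## 3. Sets with many differences

Here $L=\log|A-A|$ and $M=\log|A+A|$. Call a pair $(X,Y)$ of $A$-valued variables *rigid* if $H(X,Y)=H(X-Y)=L$. This condition is symmetric in $X$ and $Y$, and a rigid pair is determined by its difference. To obtain one, choose a representation of each element of $A-A$ and pick one of these representations uniformly.

The plan is to find a random shift $h$ of large entropy that nearly preserves the distribution of a sum. Lemma 4 then rules this out.

### The configuration

Start with a rigid pair $(x,y)$. Let $P$ be a copy of $x$ over $y$, and let $Q$ be a copy of $y$ over $(x,P)$. Then $H(x,y,P)\ge2L-a$, so
$$H(x,y,P,Q)=2H(x,y,P)-H(x,P)\ge4L-4a.$$
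Let $(x',y')$ be a copy of $(x,y)$ over $(x+y,P,Q)$, a tuple of entropy at most $M+L$. Write
$$\Pi=(x,y,x',y'),\qquad N=H(\Pi),\qquad T=H(\Pi,P,Q).$$
We use only the following three properties.

- All six variables lie in $A$, and $x+y=x'+y'$.
- The pairs $(x,y)$, $(x',y')$, $(P,Q)$, $(x,Q)$, $(x',Q)$, $(P,y)$, $(P,y')$ are rigid.
- $T\ge2(4L-4a)-M-L=9\ell-17\varepsilon$.

In particular, $N\ge H(\Pi\mid P,Q)=T-L\ge5\ell-17\varepsilon$. The tuple $\Pi$ is a parallelogram with sides
$$h=x'-x=y-y',\qquad u=y'-x=y-x'.$$
The three properties and the variable $h$ are preserved by the relabelling
$$(x,y,x',y',P,Q)\longmapsto(y',x',y,x,Q,P). \tag{3.1}$$

### Step 1: $h$ has large entropy

By submodularity,
$$H(h)\le H(x,x')+H(y,y')-N,\qquad H(u)\le H(x,y')+H(x',y)-N.$$
Since $h+u=y-x$ and $(x,y)$ is rigid, $(h,u)$ determines $\Pi$. So $N\le H(h)+H(u)$, which gives
$$3N\le H(x,x')+H(y,y')+H(x,y')+H(x',y) \tag{3.2}$$
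and
$$H(h)\ge N-H(u)\ge2N-4a\ge2\ell-42\varepsilon. \tag{3.3}$$

The proof of (3.2) also works conditionally on $(P,Q)$. The four terms on the right are then at most $a+H(h\mid x,Q)$, $a+H(h\mid y',P)$, $2a$ and $2a$. Hence
$$H(h\mid x,Q)+H(h\mid y',P)\ge3(T-L)-6a\ge3\ell-63\varepsilon. \tag{3.4}$$

### Step 2: $h$ is nearly independent of $P+y'$

Suppose $p,q,p+v,q+v$ are the four vertices of $\Pi$, and $R\in\{P,Q\}$ is such that $(p,R)$ is rigid. Since $R+(p+v)\in A+A$, we have $H(p,R+v)\le a+M$. Likewise $H(q,R+v)\le a+M$. Rigidity gives
$$
\begin{aligned}
H(R+v)&\ge H(R-p\mid p+v)=H(p,R\mid p+v)\\
&\ge H(p,p+v)+H(R\mid\Pi)-a.
\end{aligned}
$$
By submodularity,
$$H(p,q,R+v)\le3a+2M-H(p,p+v)-H(R\mid\Pi). \tag{3.5}$$

Apply (3.5) with $(p,q,v,R)=(x,y',h,Q)$ and with $(y',x,h,P)$. The tuples $(x,y',Q+h)$ and $(x,y',P+h)$ together determine $P-Q$, hence all six variables. Also $H(P\mid\Pi)+H(Q\mid\Pi)\ge T-N$. Submodularity therefore gives
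$$T+H(x,y')\le6a+4M-H(x,x')-H(y,y')-(T-N).$$
Combining this with (3.2), we get
$$H(x',y)\ge2T+2N-6a-4M.$$

Now apply (3.5) with $(p,q,v,R)=(x',x,u,Q)$. Since $H(Q\mid\Pi)\ge T-N-a$, it gives
$$H(x,x',Q+u)\le10a+6M-3T-N.$$
Put $s=P+y'$. The tuple $(x,x',Q+u)$ determines $h$. Together with $s$, it determines $P+u=s-x$, hence $P-Q$, hence all six variables. Thus $T\le H(x,x',Q+u)+H(s\mid h)$, and
$$H(s\mid h)\ge4T+N-10a-6M\ge3\ell-111\varepsilon.$$
Set $\mu=112\varepsilon$. Since $H(s)\le M$, we have shown
$$H(s\mid h)\ge M-\mu,\qquad I(s;h)\le\mu. \tag{3.6}$$

### Step 3: a second shift

Let $h^*$ be a copy of $h$ over $s$. Since $s+h=P+y\in A+A$, also $s+h^*\in A+A$. By (2.2) for the pair $(P,y')$,
$$H(P+h^*)\le3\ell+5\varepsilon+\mu.$$

Next, $I(s;h^*\mid h)\le I(s,h;h^*)=I(s;h^*)\le\mu$. So $H(s\mid h,h^*)\ge M-2\mu$ by (3.6), and therefore $I(h^*-h;\,s+h)\le2\mu$. Apply (2.3) to the pair $(P,y)$, whose sum is $s+h$, with $R=h^*-h$. This gives
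$$H(h^*-h)\le2\ell+10\varepsilon+6\mu.$$

The triple $(P+h^*,\,y,\,h^*-h)$ determines $y'+h^*=y+(h^*-h)$. It thus determines $P-y'$, and hence $(P,y',h,h^*)$. The entropy of the triple is at most $7\ell+17\varepsilon+7\mu$, while
$$H(P,y',h,h^*)=L+H(h\mid y',P)+H(h^*\mid s)\ge4\ell+H(h\mid y',P)+H(h)-\mu.$$
Consequently
$$H(h)+H(h\mid y',P)\le3\ell+17\varepsilon+8\mu=3\ell+913\varepsilon.$$

By the relabelling (3.1), the same bound holds for $H(h)+H(h\mid x,Q)$. Adding the two bounds and using (3.3) and (3.4), we obtain
$$7\ell-147\varepsilon\le6\ell+1826\varepsilon.$$
So $\ell\le1973\varepsilon$. This gives (2.1) and proves the first inequality of Theorem 1. ∎

## 4. Sets with many sums

Now $L=\log|A+A|$ and $M=\log|A-A|$. In this section an $A$-valued pair is *rigid* if $H(X,Y)=H(X+Y)=L$. Such pairs exist as before. We construct a rigid pair to which Lemma 5 applies after conditioning.

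### The configuration

Let $(P_0,P_1)$ be rigid. For $i=1,2,3$, let $P_{i+1}$ be a copy of $P_{i-1}$ over $P_i$. Every consecutive pair is rigid, and
$$H(P_{i+1}\mid P_0,\dots,P_i)\ge L-a=2\ell-2\varepsilon\qquad(0\le i\le3).$$
Put $V=(P_0,\dots,P_4)$. Then
$$H(V)\ge10\ell-6\varepsilon,\qquad 6\ell-2\varepsilon\le H(P_0,P_1,P_4)\le6\ell+2\varepsilon, \tag{4.1}$$
and for $i=1,3$,
$$H(P_i+P_{i+1}-P_0)\ge H(P_i,P_{i+1}\mid P_0)\ge4\ell-4\varepsilon. \tag{4.2}$$

Let $V'$ be a copy of $V$ over $(P_1,P_2,P_4,P_3-P_0)$. It has the form
$$V'=(P_0+u,\ P_1,\ P_2,\ P_3+u,\ P_4).$$
Let $V''$ be a copy of $V'$ over $(P_1,P_3+u,P_4,P_2-P_0-u)$. It has the form
$$V''=(Z,\ P_1,\ P_2+h,\ P_3+u,\ P_4),\qquad Z=P_0+u+h.$$
Both $V'$ and $V''$ have the law of $V$. In particular, $(Z,P_1)$ and $(P_2+h,P_3+u)$ are rigid.

Each of the two conditioning tuples consists of a rigid pair, an element of $A$ and an element of $A-A$. Its entropy is at most $L+a+M=9\ell+3\varepsilon$. Hence
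$$H(u,h\mid V)\ge2\big(H(V)-9\ell-3\varepsilon\big)\ge2\ell-18\varepsilon. \tag{4.3}$$
We apply Lemma 5 to $(P_1,Z)$ conditionally on
$$E=(P_1-P_0,\ P_4-P_0).$$

### Step 1: $Z$ is nearly independent of $V$

Given $V$, the variable $Z$ determines $(P_2+h)+(P_3+u)$, and hence $(u,h)$ by rigidity. By (4.3),
$$I(P_1;Z\mid E)\le I(V;Z)\le a-(2\ell-18\varepsilon)=20\varepsilon. \tag{4.4}$$

### Step 2: given $E$, the difference $Z-P_1$ reveals little about $P_1$

Both $(P_3,\,P_4-P_0)$ and $(P_3+u,\,P_4-P_0-u)$ determine $P_3+P_4-P_0$. The first has entropy at most $a+H(P_4-P_0)$. The second lies in $A\times(A-A)$. Submodularity and (4.2) give
$$H(P_3,u\mid P_4-P_0)\le2a+M-(4\ell-4\varepsilon)=3\ell+9\varepsilon.$$

Similarly, both $(P_2,\,P_1-P_0-u)$ and $(P_2+h,\,P_1-Z)$ determine $P_1+P_2-P_0-u$, which has the law of $P_1+P_2-P_0$. Thus
$$H(P_2,h\mid P_1-P_0-u)\le3\ell+9\varepsilon.$$

Since $(E,u)$ determines $P_1-P_0-u$, the chain rule gives
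$$H(P_2,P_3,u,h\mid E)\le6\ell+18\varepsilon.$$
On the other hand, (4.1) and (4.3) give
$$H(P_2,P_3,u,h\mid E,P_1)=H(V,u,h)-H(P_0,P_1,P_4)\ge6\ell-26\varepsilon.$$
As $Z-P_1$ is determined by $(E,u,h)$, we conclude that
$$I(P_1;Z-P_1\mid E)\le44\varepsilon. \tag{4.5}$$

### Step 3: $P_1$ has large entropy given $E$

Apply (2.3) to $(X,Y)=(P_1,-P_0)$ and $R=P_0-P_4$. Here $s=P_1-P_0$ and $s+R=P_1-P_4\in A-A$. Since $H(R)\le M$, we get
$$3H(R\mid s)\le2H(R)+2\ell+10\varepsilon\le8\ell+12\varepsilon.$$
So $H(E)=H(s)+H(R\mid s)\le\frac{17}3\ell+5\varepsilon$. By (4.1), $H(P_1\mid E)\ge\frac13\ell-7\varepsilon$. By (4.4),
$$H(P_1\mid Z,E)\ge\tfrac13\ell-27\varepsilon. \tag{4.6}$$

### Conclusion

The sum $P_1+Z$ determines $(P_1,Z)$, and this remains true after conditioning on any value of $E$. Apply Lemma 5 for each value and average. By (4.4)–(4.6),
$$4\ell-324\varepsilon\le2\ell+2\varepsilon+78\cdot44\,\varepsilon+233\cdot20\,\varepsilon.$$
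So $\ell\le4209\varepsilon$. This gives (2.1) and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Let $F(i,j)$ be the entropy of a sum of $i$ variables with the law of $X$ and $j$ variables with the law of $Y$, all independent. Put
$$g(i,j)=H(X-Y)-\tfrac12\big(F(i,j)+F(j,i)\big).$$
Then $g$ is symmetric and $|g(i,j)|=O(i+j+1)$. We must show that $g(1,0)\le e\,(g(1,0)-g(1,1))$.

The Kaimanovich–Vershik inequality [6] states that
$$H(U+V+W)-H(U+V)\le H(V+W)-H(V)$$
for independent $U,V,W$. It shows that $j\mapsto g(k,j)$ is convex.

If $W$ is independent of $(X,Y)$, then
$$H(X-Y)+H(W)\le H(X+W,Y+W)\le H(X+W)+H(Y+W).$$
Take $W$ to be a sum of $k$ independent variables with the law of $X$, then with the law of $Y$, and average. This gives
$$g(k+1,0)\le g(k,0)-g(k,1). \tag{5.1}$$

**The weights.** Let $m_j=\int_0^1t^j(1-t)e^{-t}\,dt$, and put $r_k=1-m_{k-1}/m_{k-2}\in(0,1)$ for $k\ge2$. Since $m_0=1/e$ and $m_1=3/e-1$, we have $r_2=e-2$.

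Integrating the derivative of $t^{k-1}(1-t)^2e^{-t}$ over $[0,1]$ gives $(k-1)m_{k-2}-(k+2)m_{k-1}+m_k=0$. Equivalently,
$$r_k=\frac{2+r_{k+1}}{k+1+r_{k+1}}. \tag{5.2}$$
Hence $r_k\le3/(k+2)$. Using (5.2) once more,
$$(k-2)r_{k+1}\le\frac{k-2}{k+2}\Big(2+\frac3{k+4}\Big)\le2. \tag{5.3}$$

**The iteration.** Put $\delta_k=g(k,k-1)-r_kg(k,0)$. Fix $k\ge2$ and write
$$r=r_{k+1},\qquad t_j=g(k,j-1)-g(k,j),\qquad \tau=t_1+\dots+t_{k-1}.$$
The $t_j$ are nonincreasing, so $\tau\ge(k-1)t_{k-1}+(t_1-t_{k-1})$. By (5.3), $r\le(2+r)/(k-1)$. Therefore
$$2t_{k-1}+rt_1=(2+r)t_{k-1}+r(t_1-t_{k-1})\le\frac{2+r}{k-1}\,\tau.$$
Using symmetry, (5.1) and (5.2), we obtain
$$
\begin{aligned}
\delta_{k+1}&=g(k,k+1)-r\,g(k+1,0)\\
&\ge g(k,0)-\tau-2t_{k-1}-rt_1\\
&\ge g(k,0)-\frac{k+1+r}{k-1}\,\tau=\frac{k+1+r}{k-1}\,\delta_k.
\end{aligned}
$$
If $\delta_2>0$, it follows that $\delta_k\ge\binom k2\delta_2$, contradicting $\delta_k=O(k)$. Hence $g(2,1)\le(e-2)g(2,0)$.

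Put $t=g(1,0)-g(1,1)$. By convexity and (5.1),
$$g(1,0)-2t\le g(1,2)=g(2,1)\le(e-2)g(2,0)\le(e-2)t.$$
This is the required entropy inequality.

For sets, choose one representation of each element of $A-B$, and let $(X,Y)$ be uniform on these representations. Then $\log|A-B|=H(X-Y)\le2\bar H$, so
$$\log|A-B|\le e\log|A+B|-\frac{e-1}2\log|A-B|.$$
Rearranging finishes the proof. ∎

## 6. Proof of Theorem 3

We use a standard hashing fact.

**Lemma 6.** Let $p$ be prime, and let $D\subset\mathbb Z^n$ be a nonempty set whose elements are distinct modulo $p$. Some homomorphism $\phi:\mathbb Z^n\to\mathbb Z/p$ satisfies $|\phi(D)|\ge\frac12\min(|D|,p)$.

*Proof.* For uniformly random $\phi$, the expected number of ordered pairs in $D$ with equal images is at most $|D|+|D|^2/p$. Choose $\phi$ with at most this many pairs and apply Cauchy–Schwarz. ∎

Following [5], let $\Delta_k=\{x\in\mathbb Z_{\ge0}^n:\sum x_i\le k\}$. Then $|\Delta_k|=\binom{n+k}k$ and $\Delta_k+\Delta_l=\Delta_{k+l}$. Counting vectors with exactly $j$ negative coordinates gives
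$$|\Delta_k-\Delta_l|=\sum_j\binom nj\binom lj\binom{n-j+k}k. \tag{6.1}$$
Any finite subset of $\mathbb Z^n$ can be mapped linearly to $\mathbb Z$ without changing its numbers of sums and differences.

### The bound $\alpha_+>1.214$

Take $n=30m$, $U=\Delta_{18m}$ and $V=\Delta_{5m}$. By (6.1) and Stirling's formula, for large $m$,
$$|U-V|\ge\binom{30m}{4m}\binom{5m}{4m}\binom{44m}{18m}\ge e^{44.04m},\qquad |U+V|=\binom{53m}{23m}\le e^{36.275m}.$$
The exponential rates of these two binomial expressions are $44.049\ldots$ and $36.273\ldots$. Every element of $V-V$ has $\ell^1$-norm at most $10m$, so
$$|V-V|\le6^{10m}\sum_{x\in\mathbb Z^n}6^{-\|x\|_1}=6^{10m}(7/5)^{30m}\le e^{28.02m}.$$

Choose a prime $p\asymp e^{44.04m}$, and use Lemma 6 to find $\phi$ with $|\phi(U-V)|\gg p$. Put $\bar U=\phi(U)$, $\bar V=-\phi(V)$, and
$$A=(\bar U\times\bar V)\cup(\bar V\times\bar U)\subset(\mathbb Z/p)^2.$$
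Then $A+A\supset\phi(U-V)\times\phi(U-V)$, so $|A+A|\gg e^{88.08m}$. Also
$$|A-A|\le2|U+V|^2+2p|V-V|\ll e^{72.55m}.$$
Lifting $A$ to $\{0,\dots,p-1\}^2$ does not decrease the number of sums, and multiplies the number of differences by at most $4$. Hence $\alpha_+\ge88.08/72.55>1.214$.

### The bound $\alpha_->1.2718$

We enlarge the simplex of [5] slightly and intersect it with a random coset of a lattice. Take $n=600l$ and $k=300l$, with $l$ large. Put $G(t)=(1+t)\log(1+t)-t\log t$, so that $|\Delta_{tn}|=e^{nG(t)+o(n)}$. Let $D=\Delta_k-\Delta_k$. As in [5], the term $j\sim(1-1/\sqrt2)n$ of (6.1) gives $|D|\ge(1+\sqrt2)^{2n-o(n)}$.

Choose a prime $p$ between $|\Delta_l|/(4l+4)$ and $|\Delta_l|/(l+1)$. It is exponentially large in $n$, so reduction modulo $p$ is injective on all the sets below. Choose a homomorphism $\phi:\mathbb Z^n\to\mathbb Z/p$ and an element $b\in\mathbb Z/p$ uniformly and independently. Set
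$$A=\{x\in\Delta_{k+l}:\phi(x)=b\}.$$

Fix a nonzero $d=v-v'$ with $v,v'\in\Delta_k$, and an index $i$ with $d_i\ne0$. There are $p$ vectors $w\in\Delta_l$ with the same $i$th coordinate. Conditionally on $\phi(d)=0$, the corresponding events $\phi(v+w)=b$ have probability $1/p$ and are pairwise independent. By the second moment method, at least one occurs with conditional probability at least $1/2$. In that case both $v+w$ and $v'+w$ lie in $A$. Therefore
$$\mathbb E|A-A|\ge\frac{|D|-1}{2p}.$$

On the other hand, $A+A\subset\{x\in\Delta_{2k+2l}:\phi(x)=2b\}$. Put $\nu=|\Delta_{2k+2l}|/p\ge1$. Pairwise independence gives $\mathbb E|A+A|^2\le2\nu^2$. Since $\alpha_-\le2$, Jensen's inequality gives
$$\mathbb E|A-A|\le\mathbb E|A+A|^{\alpha_-}\le2\nu^{\alpha_-}.$$
Letting $l\to\infty$, we obtain
$$\alpha_-\ge\frac{2\log(1+\sqrt2)-G(1/600)}{G(301/300)-G(1/600)}=\frac{1.750417\ldots}{1.376272\ldots}>1.2718.$$

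### The inequality $\theta\ge2-1/\beta$

Let $U_0,V_0\subset\mathbb Z$ satisfy $d=|U_0-V_0|>|U_0+V_0|=s$. Take $n$ large and a prime $p\in[d^n,2d^n]$. Apply Lemma 6 to the difference set of the $n$th Cartesian powers of $U_0$ and $V_0$, and lift their images to integers. This gives
$$U,V\subset[0,p),\qquad |U-V|\ge p/4,\qquad |U+V|\le2s^n.$$

Now use the construction of [4]. Fix an integer $J\ge2/(K-1)$, put $m=\lfloor p/(2s^n)\rfloor$, and set
$$A=\{1,\dots,Jp\}\cup\bigcup_{i=1}^m(U-2ip),\qquad B=V.$$
Then $|A+B|\le(J+2)p\le K|A|$. The translates $U-V-2ip$ are disjoint, so
$$|A-B|\ge mp/4\gg p^{\,2-\log s/\log d}.$$
Taking the supremum over $U_0,V_0$ gives $\theta\ge2-1/\beta$.

### The inequality $\theta\le2-1/\beta$

Suppose $|A+B|\le K|A|$, and translate $B$ so that $0\in B$. Below, multiples of sets denote iterated sumsets. Fix $m\ge1$. By Plünnecke–Ruzsa,
$$|4^m(B-B)|\le R:=K^{2\cdot4^m}|A|.$$
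Hence for some $0\le i<m$, the symmetric set $\Lambda=4^i(B-B)$ satisfies $|4\Lambda|\le R^{1/m}|\Lambda|$.

Choose a maximal $S\subset A$ such that the translates $t+\Lambda$, for $t\in S$, are disjoint. The sets $A_t=A\cap(t+2\Lambda)$ cover $A$, and $A_t\pm B\subset t+3\Lambda$. Thus
$$|A_t-B|\le\min\big(R,\,|A_t+B|^\beta\big)\le R^{1-1/\beta}|A_t+B|.$$
If $x\in A_t+B$, then $t+\Lambda\subset x+4\Lambda$. So each $x$ lies in at most $R^{1/m}$ of the sets $A_t+B$. Summing over $t$ gives
$$|A-B|\le R^{1-1/\beta+1/m}|A+B|\ll_{K,m}|A+B|^{2-1/\beta+1/m}.$$
Since $m$ is arbitrary, $\theta\le2-1/\beta$. This completes the proof of Theorem 3. ∎

Finally, $\alpha_-\le\beta\le2e/(e+1)$ gives
$$1.2137<\theta\le\frac{3e-1}{2e}=1.31606\ldots$$
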